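\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,a4wide,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}

\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\id}{id}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}

\title{A contractible Liouville domain that embeds in no Stein surface}
\author{Claude}
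\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact contractible four-dimensional Liouville domain that has no symplectic embedding into any Weinstein four-manifold or Stein surface, although the underlying smooth manifold is Stein.
The wrapped Fukaya category of every Liouville manifold containing it has infinite Rouquier dimension, and so is not homologically smooth.
In every even dimension at least six we obtain a ball with the same properties.

The example comes from a logarithmic transform, which makes a family of non-exact punctured Lagrangian tori spiral onto an exact torus.
An action estimate for the non-exact isotopy, together with an index count, shows that the twisted Floer cohomology of this torus with every exact Lagrangian is torsion.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section*{Introduction}

A \emph{Liouville domain} is a compact manifold $X$ with a $1$-form $\lambda$ such that $\omega = d\lambda$ is symplectic and the vector field dual to $\lambda$ points outwards along $\pd X$.
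Its completion is a \emph{Liouville manifold}.
Both are called \emph{Weinstein} if the vector field is gradient-like for a Morse function.

For surfaces the two notions agree up to homotopy, and Fukaya categories can be written down from finitely many arcs.
Mamaev~\cite{M26} extends this description to surfaces with coefficients in dg-categories, and in this way recovers the wrapped Fukaya categories of some higher-dimensional manifolds fibred over a surface.
A finite description exists for every Weinstein manifold: its wrapped Fukaya category is generated by the cocores and is homologically smooth, see Chantraine--Dimitroglou Rizell--Ghiggini--Golovko~\cite{CDGG}, Ganatra~\cite{G13}, and Ganatra--Pardon--Shende~\cite{GPS}.
Two questions decide how far such methods reach.
Is the wrapped Fukaya category of every Liouville manifold smooth?
Does every Liouville domain with the topology of a Weinstein domain at least sit inside a Weinstein manifold?

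\medskip
\begin{center}\emph{
We answer both questions in the negative, for a contractible domain of dimension four.
}\end{center}
\medskip

\subsection*{Embeddings into Weinstein manifolds}
Let $M$ be the exterior of the figure-eight knot, let $Y = M \times [-1,1]$, and let $Y_m$ be obtained from $Y$ by attaching a $2$-handle with framing $m$ along a meridian in $\pd M \times \{0\}$.
The manifold $Y_m$ is contractible.
For $m<0$ it is one of the infinite order corks of Gompf~\cite{Go17}.

\begin{theorem} \label{t: embeddings}
Each of the following manifolds admits a Weinstein structure, and also admits a Liouville structure, in the same homotopy class of almost complex structures, that has no symplectic embedding into any Weinstein manifold of the same dimension.
\begin{enumerate}
\item The contractible $4$-manifold $Y_m$, for all $m \ll 0$.
\item The boundary connected sum of $Y_m$, $m \ll 0$, with any $4$-dimensional Weinstein domain.
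\item The ball $B^{2n}$, and more generally the manifold underlying any Weinstein domain of dimension $2n \ge 6$.
\end{enumerate}
\end{theorem}

The target in Theorem~\ref{t: embeddings} may have infinite type.
It may also be a Stein manifold, with the symplectic form of any exhausting strictly plurisubharmonic function.
The dimensions are optimal, since Liouville structures on surfaces and on $B^4$ are homotopic to Weinstein structures; the latter is due to Gromov and Eliashberg, see \cite[Chapter 16]{CE12}.

The first Liouville domains that are not Weinstein were found by McDuff~\cite{McD91}, Geiges~\cite{Ge95}, and Mitsumatsu~\cite{Mi95}.
They have disconnected boundary, so the obstruction is topological.
Whether there are other obstructions is a question of Cieliebak, see also Breen--Christian~\cite{BC21}.
The recent preprint~\cite{Fake} answers it with a $12$-dimensional Liouville manifold, built from the Geiges--Mitsumatsu domain, that is diffeomorphic but not symplectomorphic to a Weinstein manifold.
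Theorem~\ref{t: embeddings} excludes embeddings as well as symplectomorphisms, and does so in the lowest possible dimension.

\subsection*{Wrapped Fukaya categories that are not smooth}
For a Liouville manifold $W$ let $\W(W)$ be its wrapped Fukaya category and $D^\pi\W(W)$ the split-closed derived category.
Theorem~\ref{t: embeddings} is a consequence of the following.

\begin{theorem} \label{t: not smooth}
There is a Liouville structure on $Y$ with the following property.
Let $Q$ be a point, or a Liouville domain containing a closed oriented exact Lagrangian in its interior.
Let $W$ be a Liouville manifold into which $Y \times Q$ has an exact symplectic embedding of codimension zero.
Then
\begin{enumerate}
\item $D^\pi\W(W)$ has infinite Rouquier dimension.
\item $\W(W)$ is not homologically smooth, and $W$ is not Weinstein.
\end{enumerate}
\end{theorem}

Part (1) says that no object generates the category with a bounded number of cones.
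Some assumption on $Q$ is needed: by Eliashberg--Ogawa--Yoshiyasu~\cite{EOY} the completion of $Y \times D^2$ is symplectomorphic to a Weinstein manifold.

The closest earlier result is due to Cieliebak--Lazarev--Massoni--Moreno~\cite{CLMM}.
They prove that a certain full subcategory of the wrapped Fukaya category of an Anosov Liouville domain is not smooth, and leave the question open for the whole category.
We do not settle it for those particular domains.

\subsection*{Lagrangian spirals}
The obstruction is a geometric structure that we call a \emph{Lagrangian spiral}, see Definition~\ref{d: spiral}.
Roughly, it is a periodic isotopy of a non-compact Lagrangian whose end winds around a closed exact Lagrangian $T = \RR/\ZZ \times N$, the \emph{limit} of the spiral.
In each period the Lagrangian covers one more turn of $T$, and its Liouville class shrinks by a constant factor.
The circle factor of $T$ defines a local system with fibre $R = \FF_2[\tau^{\pm 1}]$.

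\begin{theorem} \label{t: spirals}~
\begin{enumerate}
\item The manifold $Y$ has a Liouville structure that contains a Lagrangian spiral whose limit is a torus.
\item Let $X$ be a Liouville domain containing a Lagrangian spiral with limit $T$, and let $X \hookrightarrow W$ be an exact symplectic embedding into a Liouville manifold of the same dimension.
Then $HF(C, T; R)$ is a torsion $R$-module for every exact Lagrangian $C \subset W$.
\end{enumerate}
\end{theorem}

Thus $T$ with generic holonomy along its circle factor is a non-zero brane that no exact Lagrangian detects.
In (2) there is no condition on $c_1(W)$, on $\pi_1(W)$, or on how $C$ meets $\pd X$.

\subsection*{Structure of the paper}
In \S\ref{s: construction} we define Lagrangian spirals and prove Theorem~\ref{t: spirals}\,(1).
In \S\ref{s: Floer} we prove Theorem~\ref{t: spirals}\,(2); the main steps are the action estimate in Lemma~\ref{l: action} and the index count in Proposition~\ref{p: rank}.
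In \S\ref{s: category} we deduce Theorems~\ref{t: embeddings} and~\ref{t: not smooth}.

\subsection*{Conventions}
Exact Lagrangians in a Liouville manifold are properly embedded and cylindrical at infinity.
Fukaya categories are $\ZZ/2$-graded and linear over $\FF_2$; gradings play no role in the proofs.
A symplectic embedding is exact if it preserves Liouville forms up to an exact form.
Corners of products are rounded without mention.
Pullbacks of $\lambda$ and $\omega$ are denoted by the same letters.

\section{Construction of a Lagrangian spiral}
\label{s: construction}
In \S\ref{subs: definition} we give the definition.
In \S\ref{subs: log transform} we construct the Liouville domain $Y$, in \S\ref{subs: the spiral} we find a spiral in it, and in \S\ref{subs: topology} we identify the underlying manifold.

\subsection{Lagrangian spirals}
\label{subs: definition}

\begin{defn} \label{d: spiral}
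A \emph{Lagrangian spiral} in a Liouville domain $(X,\lambda)$ consists of
\begin{itemize}
\item an infinite cyclic covering $\iota\colon \tilde X \to X$ with deck generator $\tau$;
\item a closed connected oriented Lagrangian $T = \RR/\ZZ \times N \subset \Int X$ with $\lambda|_T = 0$, whose preimage is $\tilde T = \RR \times N$, with $\tau$ acting as translation by $1$;
\item a number $\kappa > 0$ and a smooth family of connected embedded Lagrangians $L_t \subset \Int \tilde X$, $t \in \RR$.
\end{itemize}
Writing $\tilde T_{\le t} = (-\infty, t] \times N$, we require that
\begin{enumerate}
\item $L_t$ is obtained by gluing to $\tilde T_{\le t}$ a compact manifold $\Sigma_t$ with boundary $\{t\} \times N$, and the $\Sigma_t$ are pairwise disjoint and vary by a smooth isotopy;
\item $L_{t+1} = \tau L_t$;
\item the isotopy identifies $[\lambda|_{L_t}]$ with $e^{-\kappa t}\alpha$, where $\alpha = [\lambda|_{L_0}] \in H^1(L_0;\RR)$;
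\item $\omega$ vanishes on $\pi_2(\tilde X, L_t)$.
\end{enumerate}
\end{defn}

\begin{lemma} \label{l: products}
If $X$ contains a Lagrangian spiral and the interior of a Liouville domain $Q$ contains a closed oriented exact Lagrangian, then $X \times Q$ contains a Lagrangian spiral.
\end{lemma}
\begin{proof}
Let $N'$ be a component of the Lagrangian.
After adding to $\lambda_Q$ the differential of a function supported near $N'$, we have $\lambda_Q|_{N'} = 0$.
Take $\tilde X \times Q$, $T \times N'$, and $L_t \times N'$.
\end{proof}

\subsection{A logarithmic transform}
\label{subs: log transform}
We start from the torus bundle domain of \cite{Ge95, Mi95}.
Let $A = \left(\begin{smallmatrix} 2 & 1\\ 1 & 1\end{smallmatrix}\right)$, and choose linear coordinates $(v_1,v_2)$ on $\RR^2$ in which $A(v_1,v_2) = (e^{\kappa}v_1, e^{-\kappa}v_2)$ with $\kappa>0$.
Set
\[
V = \frac{\RR^2/\ZZ^2 \times \RR \times [-\frac14,\frac14]}{(v,y,s) \sim (Av, y+1, s)},
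\qquad
\lambda_V = e^{-\kappa y}\,dv_1 + s e^{\kappa y}\,dv_2 .
\]
The form $d\lambda_V$ is symplectic, and the dual of $\lambda_V$ is $-\kappa^{-1}\pd_y + 2s\,\pd_s$, so $V$ is a Liouville domain.
The torus fibres are Lagrangian, and the fibre over $(y,0)$ has Liouville class $e^{-\kappa y}[dv_1]$.

The form $\lambda_V$ vanishes on the annulus $S = \{v=0\}$.
Sending $(v,y,s)$ to the covector
\begin{equation} \label{eq: chart}
-v_1\,d(e^{-\kappa y}) - v_2\,d(s e^{\kappa y}) \in T^*_{(y,s)}S
\end{equation}
identifies a neighbourhood of $S$ symplectically with a neighbourhood of the zero section in $T^*S$.
It takes torus fibres to cotangent fibres.

Attach the round handle $D^*(\RR/\ZZ \times [\frac14,\frac34])$ to $V$ along small neighbourhoods of the two Legendrian circles $\pd S$, matching the coordinates $y \in \RR/\ZZ$.
This is the handle of Avdek~\cite{Av21} for a Liouville hypersurface that is an annulus.
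We get a Liouville domain $(V',\lambda')$ in which $S$ and the core of the handle form a torus $T' = (\RR/\ZZ)^2$, with coordinates $(y,s)$ and with $\lambda'|_{T'} = 0$.

On $T^*T'$ we use the complex coordinates
\[
w = y + is \in \CC/(\ZZ + i\ZZ), \qquad P = p_y - ip_s,
\]
so that the canonical $1$-form is $\Re(P\,dw)$.
Choose a Weinstein neighbourhood $D = \{|P| < \eps\} \hookrightarrow V'$ of $T'$ that agrees with \eqref{eq: chart} over $|s| \le \frac18$.
For small $\eps$ the torus fibre over $(y,0)$ meets $D$ exactly in the cotangent disc over $w = y$.
The form $\lambda' - \Re(P\,dw)$ is exact near $\overline D$.
After changing $\lambda'$ by the differential of a function supported in $\Int V'$, we may assume $\lambda'|_D = \Re(P\,dw)$.

Consider the diffeomorphism
\[
\Phi\colon D \setminus T' \to D \setminus T', \qquad \Phi(w,P) = \Big(w + \frac{1}{2\pi}\log P,\; P\Big).
\]
It is well defined because $w$ is taken modulo $i$.
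Glue a new copy of $D$ to $V' \setminus T'$, identifying a point of the old $D\setminus T'$ with its image under $\Phi$ in the new copy.
Call the result $Y$; the notation is justified in Proposition~\ref{p: topology}.
This logarithmic transform of multiplicity one is a form of Luttinger surgery~\cite{L95, ADK}.
We have
\[
\Phi^*\Re\Big(P\,dw - \frac{dP}{2\pi}\Big) = \Re(P\,dw).
\]
Hence $\lambda'$ extends to a smooth $1$-form $\lambda$ on $Y$ with $d\lambda$ symplectic.
Nothing has changed near the boundary, so $(Y,\lambda)$ is a Liouville domain.
The form $\lambda$ vanishes on the zero section $T$ of the new copy of $D$.

\subsection{The spiral}
\label{subs: the spiral}

\begin{prop} \label{p: spiral exists}
The domain $(Y,\lambda)$ contains a Lagrangian spiral with limit $T$.
\end{prop}
\begin{proof}
Let $\tilde V' \to V'$ be the infinite cyclic covering that unwraps the coordinate $y$ on $V$ and on $T'$.
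On the preimage $\tilde D$ of $D$ the coordinate $w$ takes values in $\CC/i\ZZ$.
The formula for $\Phi$ makes sense there and commutes with $w \mapsto w+1$.
We therefore get an infinite cyclic covering $\tilde Y \to Y$ with $\tilde T = \RR \times \RR/\ZZ$.

The torus fibre over $(a,0)$, with its point on the preimage of $T'$ removed, is a Lagrangian in $\tilde Y$.
Its intersection with the new copy of $\tilde D$ is
\[
\{P = e^{2\pi(w-a)},\ |P|<\eps\},
\]
which is the graph of $d\big(\frac{1}{2\pi}e^{2\pi(y-a)}\cos 2\pi s\big)$ over the half-cylinder $y < a + \frac{1}{2\pi}\log\eps$.
It is asymptotic to $\tilde T$ as $y \to -\infty$, and we now make it equal to $\tilde T$ there.

Fix $y_0$ with $e^{2\pi(1-y_0)} < \eps$.
Choose a smooth function $\varphi$ that vanishes on $(-\infty,0]$, has $\varphi''>0$ on $(0,\infty)$, and equals $\frac{1}{2\pi}e^{2\pi(y-y_0)}$ for $y \ge 1$.
Let $L_t$ be the punctured fibre over $(t+y_0, 0)$, with the above graph replaced by the graph of
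\[
d\big(\varphi(y-t)\cos 2\pi s\big) = \varphi'(y-t)\cos 2\pi s\,dy - 2\pi\varphi(y-t)\sin 2\pi s\,ds .
\]
The new graph lies in $\tilde D$, agrees with the old one for $y \ge t+1$, and equals $\tilde T$ for $y \le t$.
For fixed $(y,s)$ the displayed covector is an injective function of $t \le y$.
So $L_t$ is embedded, and conditions (1) and (2) of Definition~\ref{d: spiral} hold.

The group $H_1(L_t) = \ZZ^2$ is generated by loops in the torus fibre that avoid $\tilde D$.
Hence $[\lambda|_{L_t}] = e^{-\kappa(t+y_0)}[dv_1]$, which gives (3).

The closed forms $dv_1, dv_2$ on the preimage of $V$ are exact on a tubular neighbourhood of the preimage of $S$.
So they are cohomologous to forms that vanish on such a neighbourhood, and these extend by zero to closed forms on $\tilde Y$.
The extensions restrict to a basis of $H^1(L_t;\RR)$.
Thus a loop in $L_t$ that bounds a disc in $\tilde Y$ is null-homologous in $L_t$.
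The disc has zero area by Stokes' theorem, which gives (4).
\end{proof}

\subsection{The underlying manifold}
\label{subs: topology}

\begin{prop} \label{p: topology}
The manifold $Y$ is diffeomorphic to $M \times [-1,1]$, where $M$ is the exterior of the figure-eight knot.
\end{prop}
\begin{proof}
Remove a neighbourhood of the circle $\{v=0\}$ from the torus bundle $\{s=0\} \subset V$.
What remains is the once-punctured torus bundle with monodromy $A$, which is $M$.
A tubular neighbourhood of $S$ in $V$, together with the round handle, is a tubular neighbourhood of $T'$, and we identify it with $\overline D = T' \times D^2$.
So $V'$ is obtained from $\overline D$ by attaching $M \times [-1,1]$, with $\pd M \times [-1,1]$ glued to a tubular neighbourhood of the torus $\{s=0\} \subset \pd \overline D$.

It follows that $Y$ is obtained in the same way from the torus
\[
\Phi(\{s=0\}) = \{\arg P = 2\pi s\} \subset \pd\overline D .
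\]
The diffeomorphism $(w,P) \mapsto (w, e^{-2\pi i s}P)$ of $\overline D$ takes this torus to $\{P = \eps\}$.
Therefore $Y$ is the union of $M \times [-1,1]$ and $\pd M \times D^2$ along the product of $\pd M$ with an arc in $\pd D^2$.
This only adds a collar to $M$.
\end{proof}

\section{Floer theory of a spiral}
\label{s: Floer}
Throughout this section $X \subset W$ and $C$ are as in Theorem~\ref{t: spirals}\,(2).
We study Floer complexes of $C$ with the immersed, non-compact, and in general non-exact Lagrangians $\iota\colon L_t \to W$.
In \S\ref{subs: strips} we define the relevant strips and prove compactness.
In \S\ref{subs: action} we bound their energy.
In \S\ref{subs: operators} we define the Floer operators, and in \S\ref{subs: index} we use them to compute the rank of $HF(C,T;R)$.

\subsection{Strips}
\label{subs: strips}
After adding an exact form with compact support, we may assume that the Liouville form $\lambda$ of $W$ extends that of $X$.
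After a compactly supported Hamiltonian isotopy, we may assume that $C$ is transverse to $\iota|_{L_0}$.
It is then transverse to $T$ and to $\iota|_{L_n}$ for all $n \in \ZZ$.
Write $\lambda|_C = df_C$ and set
\[
I_n = L_n \cap \iota^{-1}(C), \qquad I = \tilde T \cap \iota^{-1}(C).
\]

Fix a compatible almost complex structure on $W$ that is of contact type near $\pd X$ and at infinity.
All almost complex structures below are compatible with $\omega$.
They differ from the fixed one only on a fixed compact subset of $\Int X$, which contains a neighbourhood of the compact set $\bigcup_t \iota(L_t)$.
Distances in $\tilde X$ are measured in a metric pulled back from $X$.

Fix an integer $n \ge 1$ and a smooth non-increasing function $\beta\colon \RR \to [0,n]$ with $|\beta'| \le 1$, equal to $n$ on $(-\infty,0]$ and to $0$ on $[2n,\infty)$.
A \emph{profile} is one of the following functions $t\colon \RR \to [0,n]$:
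\begin{itemize}
\item the constants $0$ and $n$;
\item $\beta(\sigma)$ and $\beta(-\sigma)$;
\item $t_\theta(\sigma) = \beta(2n+\theta-|\sigma|)$ for $\theta \ge 1$, and $t_\theta = (1-\theta)n + \theta t_1$ for $0 \le \theta \le 1$.
\end{itemize}
The family $t_\theta$ runs from the constant $n$ to the concatenation of $\beta(\sigma)$ and $\beta(-\sigma)$.
Every profile is monotone on each half-line, so
\begin{equation} \label{eq: profile}
|t'| \le 1, \qquad \int_\RR e^{\kappa t}|t'|\,d\sigma \le \frac{2}{\kappa}e^{\kappa n}.
\end{equation}

Given a profile and a family $J_{\sigma,\rho}$ that is independent of $\sigma$ near $\pm\infty$, a \emph{strip} is a pair of smooth maps $u\colon \RR\times[0,1] \to W$ and $\hat u\colon \RR \to \tilde X$ such that
\[
\pd_\sigma u + J_{\sigma,\rho}\,\pd_\rho u = 0, \qquad u(\sigma,0) \in C, \qquad u(\sigma,1) = \iota\hat u(\sigma), \qquad \hat u(\sigma) \in L_{t(\sigma)} .
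\]
We require that $\hat u$ converges as $\sigma \to \pm\infty$ to points $x_\pm \in I_{t(\pm\infty)}$, that $u$ converges to $\iota(x_\pm)$, and that the energy $\int|\pd_\sigma u|^2$ is finite.
By the maximum principle all strips lie in one compact set $W_0 \subset W$, independent of $n$.

\begin{lemma} \label{l: compactness}
Fix $n$, and consider a set of strips with bounded energy, for families $J_{\sigma,\rho}$ that are bounded in $C^\infty$.
Then $|du|$ and the diameter of $\hat u(\RR)$ are bounded on this set.
\end{lemma}
\begin{proof}
Suppose that $|du|$ is unbounded.
Rescaling gives a non-constant holomorphic plane or half-plane $v$ of finite energy.
If $v$ arises at the boundary $\rho = 1$, then its boundary lifts to some $L_t$, or else to $\tilde T$; the latter happens when the points $\hat u(\sigma)$ escape along the end and we translate them back by powers of $\tau$.
Planes, and half-planes with boundary on $C$ or $T$, are excluded by removal of singularities and exactness.

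So suppose that the boundary of $v$ lifts to $L_t$.
As the energy is finite, there are semicircles of radii tending to infinity whose images have lengths tending to zero.
The boundaries of the corresponding half-discs are eventually mapped into $\Int X$.
By the integrated maximum principle~\cite[Lemma 7.2]{AS10}, the half-discs are mapped into $X$.
Hence $v$ lifts to a half-plane in $\tilde X$ with boundary on $L_t$.
Now $L_t$ is embedded and agrees with $\tilde T_{\le t}$ outside a compact set.
So the endpoints of the lifted semicircles are joined by arcs in $L_t$ whose lengths tend to zero.
Closing up the half-discs along these arcs, we see that the energy of $v$ is a limit of areas of discs with boundary on $L_t$.
It vanishes by Definition~\ref{d: spiral}\,(4), a contradiction.

For the second claim, note that $C \cap \iota(L_0) = C \cap \iota(L_n)$ is a finite set.
Choose a neighbourhood $O$ of it so small that each component of $L_0 \cap \iota^{-1}(O)$ has diameter at most $1$ and contains exactly one point of $I_0$.
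By the gradient bound there is $\delta>0$ with the following property.
If the profile is identically $0$ or $n$ on $[\sigma-1,\sigma+1]$, and the energy over this interval is less than $\delta$, then $u(\{\sigma\}\times[0,1]) \subset O$.
The remaining values of $\sigma$ are covered by a bounded number of unit intervals.
On each of these $\hat u$ moves a bounded distance, and between consecutive ones it stays in a single component.
\end{proof}

The last paragraph of the proof also shows that any $C^\infty_{\mathrm{loc}}$-limit of translates of such strips converges at both ends.
So a sequence of strips with bounded energy and a fixed endpoint has a subsequence converging to a broken strip, without bubbles.

\subsection{The action estimate}
\label{subs: action}
The isotopy $L_t$ need not be exact, so the usual energy bound for moving boundary conditions is not available.
We use instead that its flux is proportional to the Liouville class.

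Let $\LL = \{(t,x) \colon x \in L_t\} \subset \RR \times \tilde X$, and let $\bar\LL$ be its universal cover, with deck group $\pi_1(L_0)$.
Fix a component $E \subset \bar\LL$ of the preimage of $\{(t,x)\colon x \in \tilde T_{\le t}\}$.
Let $f\colon \bar\LL \to \RR$ be the function that vanishes on $E$ and is a primitive of $\lambda$ on each slice $\{t = \mathrm{const}\}$.
By Definition~\ref{d: spiral}\,(3),
\begin{equation} \label{eq: periods}
f \circ \gamma = f + e^{-\kappa t}\alpha(\gamma) \quad \text{for } \gamma \in \pi_1(L_0).
\end{equation}
The map $(t,x) \mapsto (t+1,\tau x)$ has a lift $\bar\tau$ to $\bar\LL$ that preserves $E$, and $f \circ \bar\tau = f$.

\begin{lemma} \label{l: primitive}
On $\bar\LL$ we have $\lambda = df + (\kappa f + g)\,dt$ for a bounded function $g$.
\end{lemma}
\begin{proof}
The form $\lambda - df$ vanishes on the slices, so the equation defines a function $g$.
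By \eqref{eq: periods} the form $df + \kappa f\,dt$ is invariant under the deck group, so $g$ descends to $\LL$.
It is invariant under $\bar\tau$ and vanishes on $E$.
Hence it takes all its values on the compact set $\bigcup_{t \in [0,1]}\{t\}\times\Sigma_t$.
\end{proof}

For $x \in I_0$ choose a point $\bar x \in \bar\LL$ over $(0,x)$, lying in $E$ if $x \in \tilde T_{\le 0}$.
Transport these choices to $I_n$ by $\bar\tau^n$.
The numbers $\A(x) = f(\bar x) - f_C(\iota x)$ then range over a finite set that does not depend on $n$.

Given a strip, lift the path $(t,\hat u)$ to a path $\bar u$ in $\bar\LL$ starting at $\bar x_-$.
It ends at $\gamma\bar x_+$ for some $\gamma \in \pi_1(L_0)$.
We call
\[
\mathrm w(u) = -\alpha(\gamma)
\]
the \emph{weight} of the strip.
The weight is locally constant in families and additive under breaking.
It vanishes if $\hat u(\sigma) \in \tilde T_{\le t(\sigma)}$ for all $\sigma$.

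\begin{lemma} \label{l: action}
Suppose that all $J_{\sigma,\rho}$ lie in a fixed $C^0$-bounded set.
There is a constant $K>0$, independent of $n$, such that every strip satisfies
\[
\mathrm w(u) \ge \frac12\int_{\RR\times[0,1]} e^{\kappa t(\sigma)}|\pd_\sigma u|^2 - Ke^{\kappa n}.
\]
For the constant profile $0$ the same holds with $n$ replaced by $0$.
\end{lemma}
\begin{proof}
Set
\[
\eta(\sigma) = \int_0^1|\pd_\sigma u|^2\,d\rho, \qquad
\A(\sigma) = f(\bar u(\sigma)) - f_C(u(\sigma,0)) - \int_0^1\lambda(\pd_\rho u)\,d\rho .
\]
Since $\omega(\pd_\sigma u,\pd_\rho u) = |\pd_\sigma u|^2$, we have
\[
\frac{d}{d\sigma}\int_0^1\lambda(\pd_\rho u)\,d\rho = \eta + \lambda(\pd_\sigma u)\big|_{\rho=1} - \lambda(\pd_\sigma u)\big|_{\rho=0}.
\]
By Lemma~\ref{l: primitive} this gives $\A' = -\eta - (\kappa f + g)t'$.
The function $f$ is unbounded, but the definition of $\A$ lets us eliminate it:
\[
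(e^{\kappa t}\A)' = -e^{\kappa t}\Big(\eta + t'\Big(g + \kappa f_C + \kappa\int_0^1\lambda(\pd_\rho u)\,d\rho\Big)\Big).
\]
Both $f_C$ and $|\lambda|$ are bounded on $W_0$, and $|\pd_\rho u| = |\pd_\sigma u|$.
So the inner bracket is at most $c_1(1+\sqrt\eta)$ in absolute value, with $c_1$ independent of $n$.
Using $|t'|\le 1$ we get
\[
(e^{\kappa t}\A)' \le e^{\kappa t}\Big(-\frac{\eta}{2} + c_2|t'|\Big), \qquad c_2 = c_1 + \frac{c_1^2}{2}.
\]
By \eqref{eq: periods} the integral of the left-hand side over $\RR$ is
\[
e^{\kappa t(+\infty)}\A(x_+) - e^{\kappa t(-\infty)}\A(x_-) - \mathrm w(u).
\]
The claim follows from \eqref{eq: profile}, with $K = 2c_2/\kappa + 2\max|\A(x)|$.
\end{proof}

\begin{remark}
The sign of $\kappa$ enters through \eqref{eq: profile}.
For $\kappa<0$ the integral there is not bounded by a fixed multiple of $e^{\kappa n}$, and the argument fails.
This is why we glued by $\Phi$ and not by $\Phi^{-1}$ in \S\ref{subs: log transform}.
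\end{remark}

\subsection{Floer operators}
\label{subs: operators}
For an $\FF_2$-vector space $Z$ let $\widehat Z$ be the space of series $\sum_i q^{a_i}z_i$ with $z_i \in Z$ and real exponents $a_i \to \infty$.
It is a complete vector space over the Novikov field $\Lambda = \widehat{\FF}_2$, with $\val$ given by the smallest exponent that occurs.
For an operator $\Theta$ we write $\val\Theta \ge a$ if $\val\Theta\xi \ge \val\xi + a$ for all $\xi$.
An $\FF_2$-linear map extends to an operator with $\val \ge 0$, and the extension of an injective map preserves $\val$.

Let $U_n$ and $U$ be the $\FF_2$-vector spaces with bases $I_n$ and $I$.
The deck transformation $\tau$ makes $U$ a free $R$-module of finite rank.
Choose a generic family $J_\rho$, independent of $\sigma$ and of $n$.
Counting rigid $J_\rho$-holomorphic strips between $C$ and $T$, with boundary lifted to $\tilde T$, defines an $R$-linear differential $\pd$ on $U$.
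By definition $HF(C,T;R) = H(U,\pd)$.

For the non-constant profiles choose generic perturbations $J_{\sigma,\rho}$ of $J_\rho$, compactly supported in $\sigma$.
Along the family $t_\theta$ we take $J_\rho$ itself at $\theta=0$ and the glued perturbations for $\theta \gg 0$.
We take the perturbations so small that Lemma~\ref{l: action} holds with one constant $K$ for all $n$.
For the profile $\beta(\sigma)$ we also require that every $J_{\sigma,\rho}$-holomorphic strip of index zero between $C$ and $T$ is constant.
This holds for small perturbations, since otherwise we would obtain in the limit a non-constant broken $J_\rho$-holomorphic strip of index zero.

Near its boundary $\rho=1$ a strip lifts to $\tilde X$, where the boundary condition is embedded.
So Fredholm theory, transversality, and gluing are the usual ones, see Floer~\cite{F88} and Seidel~\cite[\S\S 8--9]{S08}.
Constant strips cause no difficulty.
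Indeed, as the $\Sigma_t$ are disjoint, a constant strip with non-constant profile lies in $\tilde T_{\le\min t}$; its linearised boundary conditions are then constant, and it is regular of index zero.

Count each rigid strip as $x_- \mapsto q^{\mathrm w(u)}x_+$.
The constant profiles, the profiles $\beta(\sigma)$ and $\beta(-\sigma)$, and the family $t_\theta$ give, respectively, operators
\[
d_0 \text{ on } \widehat U_0, \qquad d_n \text{ on } \widehat U_n, \qquad F\colon \widehat U_n \to \widehat U_0, \qquad G\colon \widehat U_0 \to \widehat U_n, \qquad H \text{ on } \widehat U_n .
\]
By Lemma~\ref{l: action} an upper bound on the weight bounds the energy.
So by Lemma~\ref{l: compactness} the sums converge, and the one-dimensional moduli spaces of given weight are compact up to breaking.
We obtain
\begin{equation} \label{eq: relations}
d_0^2 = 0, \qquad d_0F = Fd_n, \qquad d_nG = Gd_0, \qquad GF = \id + d_nH + Hd_n,
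\end{equation}
and Lemma~\ref{l: action} gives
\begin{equation} \label{eq: bounds}
\val F,\ \val G,\ \val H \ \ge\ -Ke^{\kappa n}.
\end{equation}

Far along the end these operators are close to those of the pair $(C,T)$.

\begin{lemma} \label{l: locality}~
\begin{enumerate}
\item For every $\ell$ there is $h$ such that the following holds for all $n \ge 0$.
If one of $x_\pm \in I_n$ lies in $\tilde T_{\le n-h}$, then the coefficients of $x_+$ in $d_nx_-$ and in $\pd x_-$ differ by an element of valuation at least $\ell e^{\kappa n}$.
The second coefficient is read as zero unless both points lie in $\tilde T_{\le n}$.
\item For fixed $n$ we have $\val(Fx - x) \to \infty$ as $x \in I$ tends to $-\infty$ in $\tilde T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{l: action}, a strip with constant profile $n$ and weight less than $\ell e^{\kappa n}$ has energy at most $2(\ell+K)$.
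Translating by $\tau^{-n}$ and applying Lemma~\ref{l: compactness}, we bound the diameter of $\hat u(\RR)$ independently of $n$.
For large $h$, such a strip with an endpoint in $\tilde T_{\le n-h}$ therefore has $\hat u(\RR) \subset \tilde T_{\le n}$.
So it has weight zero and is counted by $\pd$.
Conversely, $\pd$ counts finitely many strips up to translation by $\tau$.
For large $h$, those with an endpoint in $\tilde T_{\le n-h}$ stay in $\tilde T_{\le n}$ and are counted by $d_n$.

(2) By Lemmas~\ref{l: action} and~\ref{l: compactness}, a strip of bounded weight that starts far enough along the end has $\hat u(\RR) \subset \tilde T_{\le 0}$.
If it is counted by $F$, then it is constant by the choice of $J_{\sigma,\rho}$.
\end{proof}

\subsection{The index count}
\label{subs: index}
Suppose that $HF(C,T;R)$ has rank $r$.
Compared with $L_0$, the Lagrangian $L_n$ covers $n$ more turns of $T$, and so carries $rn$ more classes.
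We show that $F$ loses none of them, while the room for them in $\widehat U_0$ is bounded independently of $n$.

\begin{prop} \label{p: rank}
The $R$-module $H(U,\pd)$ has rank zero.
\end{prop}
\begin{proof}
Let $r$ be the rank.
As $R$ is a principal ideal domain, $\ker\pd$ has a free complement in $U$, with a basis $b_1,\ldots,b_{r'}$.
Choose cycles $z_1,\ldots,z_r$ that give a basis of $H(U,\pd)$ modulo torsion, and $R$-linear maps $\zeta_i\colon U \to R$ with $\zeta_i\pd = 0$ and $\zeta_i(z_j) = \delta_{ij}$.
The elements $z_i$, $b_j$, $\pd b_j$ form a basis of $U \otimes_R \FF_2(\tau)$.
For $a \in \ZZ$ let $Z_a$ and $B_a$ be the $\FF_2$-spans of the $\tau^kz_i$ and of the $\tau^kb_j$ with $k \le a$.

Put $\ell = 2K+1$ and take a large integer $h$, independent of $n$.
We can then regard $Z_{n-h}$ as a subspace of $U_n$, and $Z_{-h}$, $B_{-h}$, $\pd B_{-h}$ as subspaces of $U_0$.
Define $\zeta\colon U_n \to Z_{n-h}$ as follows.
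It sends $x \in I \cap \tilde T_{\le n}$ to $\sum_i\zeta_i(x)z_i$ with all terms $\tau^kz_i$, $k>n-h$, removed, and it sends the other points of $I_n$ to zero.
This map is the identity on $Z_{n-h}$.
Moreover, $Z_{n-h}$ and $\zeta$ involve only generators in $\tilde T_{\le n-h+c}$, where $c$ depends only on the $z_i$ and $\zeta_i$.
So for $h$ large, Lemma~\ref{l: locality}\,(1) and the identities $\pd z_i = 0$ and $\zeta_i\pd = 0$ give
\begin{equation} \label{eq: almost}
\val\big(d_n|_{\widehat Z_{n-h}}\big) \ge \ell e^{\kappa n}, \qquad \val(\zeta d_n) \ge \ell e^{\kappa n}, \qquad \val\big((d_0-\pd)|_{\widehat B_{-h}}\big) \ge \ell .
\end{equation}
As $\pd$ is injective on $B_{-h}$, the last inequality shows that $d_0$ preserves valuations on $\widehat B_{-h}$.
Consider
\[
\Psi_n\colon \widehat Z_{n-h} \oplus \widehat B_{-h} \oplus \widehat B_{-h} \to \widehat U_0, \qquad (z,b,b') \mapsto Fz + b + d_0b' .
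\]

\emph{Step 1: $\Psi_n$ is injective.}
Suppose that $Fz + b + d_0b' = 0$.
Applying $d_0$ gives $d_0b = Fd_nz$.
By \eqref{eq: bounds} and \eqref{eq: almost},
\[
\val b \ge \val z + (\ell-K)e^{\kappa n}, \qquad \val b' = \val(Fz+b) \ge \val z - Ke^{\kappa n}.
\]
Applying $\zeta G$ instead and using \eqref{eq: relations} gives
\[
z = \zeta d_nHz + \zeta Hd_nz + \zeta Gb + \zeta d_nGb' .
\]
Each term on the right has valuation at least $\val z + (\ell-2K)e^{\kappa n} = \val z + e^{\kappa n}$.
Hence $z=0$, and then $b = b' = 0$.

\emph{Step 2: comparison of codimensions.}
The $\FF_2$-linear map
\[
\psi\colon Z_{-h}\oplus B_{-h}\oplus B_{-h} \to U_0, \qquad (z,b,b') \mapsto z + b + \pd b',
\]
is injective and does not depend on $n$.
The span of $I \cap \tilde T_{\le 0}$ is a finitely generated free $\FF_2[\tau^{-1}]$-module of finite codimension in $U_0$, and the image of $\psi$ is a submodule of full rank in it.
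So the cokernel of $\psi$ has finite dimension $c_0$.

For $k \ge 0$ let $P_k = Z_{-h-k}\oplus B_{-h-k}\oplus B_{-h-k}$.
Then $\psi(P_k)$ has a complement $P_k'$ in $U_0$ of dimension $c_0 + (r+2r')k$.
Fix $n$.
By both parts of Lemma~\ref{l: locality} we can choose $k$ so large that $\Psi_n-\psi$ has valuation at least $1$ on $\widehat P_k$.
The map
\[
\widehat P_k \oplus \widehat P_k' \to \widehat U_0, \qquad (p,p') \mapsto \Psi_np + p',
\]
then differs from a valuation-preserving isomorphism by an operator of valuation at least $1$.
So it is an isomorphism, with inverse given by a geometric series.
Thus $\Psi_n(\widehat P_k)$ has codimension $c_0 + (r+2r')k$ over $\Lambda$ in $\widehat U_0$.
On the other hand, $\widehat P_k$ has codimension $rn + (r+2r')k$ in the source of $\Psi_n$.
By Step 1 we get $rn \le c_0$.
This holds for every $n$, so $r=0$.
\end{proof}

\section{The wrapped Fukaya category}
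\label{s: category}
In \S\ref{subs: Rouquier} we show that a spiral forces the Rouquier dimension to be infinite.
In \S\ref{subs: proofs} we prove the theorems stated in the introduction.

\subsection{Rouquier dimension}
\label{subs: Rouquier}
For an object $\mathcal G$ of a triangulated category let $\langle\mathcal G\rangle_d$ consist of the objects built from $\mathcal G$ by finite sums, shifts, summands, and at most $d-1$ cones.
The category has finite \emph{Rouquier dimension} if it equals $\langle\mathcal G\rangle_d$ for some $\mathcal G$ and $d$.
We use three known facts.
\begin{itemize}
\item If an endomorphism $\nu$ of $\mathcal E \in \langle\mathcal G\rangle_d$ acts by zero on $\Hom^*(\mathcal G,\mathcal E)$, then $\nu^d = 0$.
This is the ghost lemma, see Rouquier~\cite[Lemma 4.11]{R08}.
\item The split-closed derived category of a homologically smooth $A_\infty$-category has finite Rouquier dimension, see Lunts~\cite[\S 3]{Lu10}.
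\item The wrapped Fukaya category of the completion of a Weinstein domain is homologically smooth~\cite{CDGG, G13, GPS}.
\end{itemize}
Bai--C\^ot\'e~\cite{BC23} study the Rouquier dimension of wrapped Fukaya categories of Weinstein manifolds and obtain lower bounds from ghost arguments.

\begin{prop} \label{p: Rouquier}
Let $X \subset W$ be as in Theorem~\ref{t: spirals}\,(2).
Then $D^\pi\W(W)$ has infinite Rouquier dimension.
\end{prop}
\begin{proof}
Let $E_k$ be the local system on $T$ with fibre $R/(\tau-1)^k$, holonomy $\tau$ along $\RR/\ZZ$, and trivial holonomy along $N$.
The category $\W(W)$ is a full subcategory of the version in which closed Lagrangians may carry local systems, see Abouzaid~\cite{A12}.
In that version short exact sequences of local systems give exact triangles.
As $E_k$ is an iterated extension of trivial local systems, $(T,E_k)$ is isomorphic to an object $\mathcal E_k$ of $D^\pi\W(W)$.

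Since $T$ is closed and exact, $\Hom^*(\mathcal E_k,\mathcal E_k) = H^*(T;\End E_k)$.
So multiplication by $\tau-1$ defines an endomorphism $\nu$ of $\mathcal E_k$ with $\nu^{k-1} \ne 0$.
For an exact Lagrangian $C$ we have
\[
\Hom^*(C,\mathcal E_k) = H\big(U\otimes_R R/(\tau-1)^k\big),
\]
with $(U,\pd)$ as in \S\ref{subs: operators}, and $\nu$ acts as $\tau-1$.
By Proposition~\ref{p: rank} and the Smith normal form, $(U,\pd)$ is a finite direct sum of complexes $R \to R$ with non-zero differential.
Hence multiplication by some non-zero $p \in R$ is null-homotopic on $U$.
Write $p = (\tau-1)^{a}p'$ with $p'(1) \ne 0$.
Then $p'$ is invertible modulo $(\tau-1)^k$, so $\nu^a$ acts by zero on $\Hom^*(C,\mathcal E_k)$.
The exponent $a = a(C)$ does not depend on $k$.

Suppose that $D^\pi\W(W) = \langle\mathcal G\rangle_d$.
After increasing $d$ we may assume that $\mathcal G$ is a finite direct sum of exact Lagrangians $C_i$.
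Let $a = \max a(C_i)$.
By the ghost lemma $\nu^{ad} = 0$ on $\mathcal E_k$ for every $k$.
This is false for $k>ad$.
\end{proof}

\subsection{Proofs of the main theorems}
\label{subs: proofs}

\begin{proof}[Proof of Theorem~\ref{t: spirals}]
Part (1) is Propositions~\ref{p: spiral exists} and~\ref{p: topology}.
Part (2) is Proposition~\ref{p: rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: not smooth}]
By Proposition~\ref{p: spiral exists} and Lemma~\ref{l: products}, the domain $Y\times Q$ contains a Lagrangian spiral.
So (1) follows from Proposition~\ref{p: Rouquier}, and (2) follows from (1) and the facts recalled in \S\ref{subs: Rouquier}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: embeddings}]
We first show that a contractible Liouville domain containing some $Y\times Q$ as an exact subdomain has no symplectic embedding into a Weinstein manifold of the same dimension.
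Such an embedding would be exact, because the source is contractible.
Its image would lie in a Weinstein subdomain, because the source is compact.
The completion of that subdomain would contradict Theorem~\ref{t: not smooth}\,(2).
The same applies to Stein manifolds, since regular sublevel sets of an exhausting strictly plurisubharmonic function are Liouville homotopic to Weinstein domains, and homotopic domains have exact symplectomorphic completions~\cite[Chapter 11]{CE12}.

(1) Orient $Y$ by the Liouville structure of \S\ref{subs: log transform}.
A knot in a contact $3$-manifold has Legendrian representatives with every sufficiently negative contact framing.
So for $m \ll 0$ we can attach the $2$-handle as a Weinstein handle~\cite{W91}.
This gives a Liouville structure on $Y_m$ that contains $Y$.
The manifold $Y_m$ is homotopy equivalent to the union of $M$ with a meridian disc, and hence to the complement of a ball in $S^3$.
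So it is contractible, and the previous paragraph applies.

The manifold $Y$ is also a bundle of once-punctured tori over an annulus.
In other words, it is an allowable Lefschetz fibration without critical points, so it has a Stein structure by Lisi--Van Horn-Morris--Wendl~\cite[Theorem B]{LVW}.
Reflecting the factor $[-1,1]$ if necessary, we may assume that this structure induces the chosen orientation.
Attaching a Weinstein handle as before gives a Weinstein structure on $Y_m$ for $m \ll 0$.
The two almost complex structures are homotopic because $Y_m$ is contractible.

(2) Join the given Weinstein domain to $Y_m$ by a Weinstein $1$-handle, using each of the two structures from (1) in turn.
One result is Weinstein, and the other contains the non-embeddable $Y_m$.
The almost complex structures agree on the given domain, which is a deformation retract, so they are homotopic.

(3) Let $n \ge 3$, and consider $Y_m \times D^*S^{n-2}$ with the non-embeddable structure on $Y_m$.
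For $p \in \pd Y_m$ the sphere $\{p\}\times S^{n-2}$ is isotropic in the boundary and has trivial conformal symplectic normal bundle.
Attach a Weinstein handle of index $n-1$ along it.
The result is a contractible Liouville domain containing $Y \times D^*S^{n-2}$, so it embeds in no Weinstein manifold.
It has a handle decomposition with indices at most $n$.
The dual handles have index at least $n \ge 3$, so the boundary is simply connected.
By the $h$-cobordism theorem the domain is diffeomorphic to $B^{2n}$.
For an arbitrary Weinstein domain of dimension $2n$, take the boundary connected sum with this ball as in (2).
\end{proof}

\end{document}
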